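\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ln}{\mathcal{L}_n}
\newcommand{\I}{\mathrm{I}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Learning Spin Glasses at Every Temperature:\\ Nearly Linear Sample Size and Entrywise Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spin glasses lie outside the bounded-width theory of Ising model learning. On a graph with $p$ vertices and degree $d$, the existing guarantees at low temperature require about $d^3$ samples to recover the edges. We show that $d\exp\{O(\sqrt{\log p})\}$ samples suffice, in polynomial time, on every graph and at every fixed temperature. The exponent of $d$ is optimal, and under Gaussian external fields the subpolynomial factor is also necessary. For the Sherrington--Kirkpatrick model, we estimate all couplings with entrywise error $n^{-1/2+o(1)}$ once $n\ge p^{1+o(1)}$, which is again optimal. The proof shows that a thresholding iteration contracts to an oracle estimator. To make that oracle accurate with so few samples, we insert random exponential margins into the loss. Near the truth, this turns each nodewise logistic model into a linear model with exactly symmetric noise.
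\end{abstract}

\section{Introduction}
Consider an Ising model
\[
\mu(x)\propto\exp\left(\tfrac12x^\top Jx+h^\top x\right),\qquad x\in\{-1,1\}^p,
\]
where $J$ is symmetric with zero diagonal. Its graph $G$ has an edge wherever $J_{ij}\neq0$. From $n$ independent draws, we want to recover $G$ and estimate $J$.

Most guarantees for this problem grow exponentially with the width $W=\max_i(|h_i|+\sum_j|J_{ij}|)$. They say little about spin glasses, in which many couplings of both signs largely cancel. Let $G$ be any graph whose degrees are at most $d\le p$, and set
\begin{equation}\label{eq:sg}
J_{ij}=\beta d^{-1/2}g_{ij}\quad(ij\in G),\qquad h_i=\beta g_i .
\end{equation}
Here $\beta>0$ is the inverse temperature. The variables $g_{ij}$ and $g_i$ are independent, and each satisfies $\E e^{sg}\le e^{s^2/2}$ for all real $s$. Gaussian variables, random signs and zero fields are all allowed. The complete graph with $d=p$ gives the Sherrington--Kirkpatrick (SK) model.

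In \eqref{eq:sg} the width is typically of order $d^{1/2}$ and a coupling is of order $d^{-1/2}$. Testing a single edge therefore takes order $d$ samples, even if all other parameters are known. We ask whether an efficient algorithm can learn the whole graph at about this cost, including at low temperature.

\subsection{Main results}
In the next two statements, $\beta$ is fixed and known, and $p\to\infty$. Probabilities refer to the parameters, the sample and the algorithm.

\begin{proposition}\label{pro1}
Assume \eqref{eq:sg}, with $|g_{ij}|\ge a$ on every edge for a fixed $a>0$. If
\[
n\ge d\exp\{100\beta(\log p)^{1/2}\},
\]
then Algorithm \ref{alg} recovers $G$ in polynomial time with probability tending to 1, uniformly in $G$ and $d$.

Conversely, let the $g_{ij}$ be random signs. No estimator has this property if the $g_i$ are standard Gaussian and $n\le d\exp\{\beta(\log p)^{1/2}\}$. None has it if $h=0$ and $n\le d\log p/(2\beta^2)$.
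\end{proposition}

Thus the sample complexity is $d\,p^{o(1)}$ at every temperature, and it is $d\exp\{\Theta(\beta\sqrt{\log p})\}$ under Gaussian fields. The magnitudes of the couplings may be arbitrary unknown real numbers above the stated lower bound. In the dense case no lower bound on them is needed.

\begin{proposition}\label{pro2}
In the SK model, let $n\ge p\exp\{100\beta(\log p)^{1/2}\}$. There is a polynomial-time estimator such that, with probability tending to 1,
\[
\max_{i\ne j}|\hat J_{ij}-J_{ij}|\le n^{-1/2}\exp\{50\beta(\log n)^{1/2}\}.
\]
If the $g_{ij}$ are standard Gaussian, then every estimator satisfies
$\pr(|\hat J_{12}-J_{12}|\le\epsilon)\le\epsilon(n+p/\beta^2)^{1/2}$ for all $\epsilon>0$.
\end{proposition}

In particular, the interaction matrix of the SK model with $\pm1$ disorder can be recovered exactly from $p^{1+o(1)}$ samples.

\subsection{Related literature and comparison}
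Efficient learning of general bounded-degree and bounded-width models was developed in \cite{Bre,VMLC,KM,WSD}. Exponential dependence on $W$ is necessary in the worst case \cite{SW}. For \eqref{eq:sg}, these results need at least $\exp(c\beta\sqrt d)$ samples.

Gaitonde and Mossel \cite{GM} obtained polynomial guarantees for the SK model and its diluted versions at high temperature. Chandrasekaran and Klivans \cite{CK}, whose work is closest to ours, removed the temperature restriction. Both analyses use the slow rate for logistic models over an $\ell_1$ ball. Up to subpolynomial factors, this rate calls for $W^2\epsilon^{-4}$ samples to reach entrywise error $\epsilon$. That means $d^3$ samples for graph recovery, and entrywise error $(p/n)^{1/4}$ in the SK model. A related line of work studies estimation in total variation under functional inequalities or bounded width \cite{AJKPV,DKY}.

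Three difficulties stand between these results and a nearly linear sample size:
\begin{itemize}
\item A Euclidean error bound of order $(d/n)^{1/2}$ for a row of $J$ identifies its support only when $n\gtrsim d^2$.
\item At low temperature the spins can be strongly correlated. Neither incoherence nor a restricted isometry property is available.
\item Even on the true support, the expansion of the logistic estimator has a remainder of order $d/n$. This is below $d^{-1/2}$ only when $n\gtrsim d^{3/2}$. The bias of logistic regression in high dimensions, and its partial correction, are studied in \cite{SC,LSMDW}.
\end{itemize}

Our treatment of the first difficulty comes from the analysis of Hard Thresholding Pursuit by Zhang, Li, Liu, Wang and Yin \cite{ZLLWY}. For linear regression under restricted isometry, they show that the iterates contract in Euclidean norm towards the oracle estimator, and so inherit its entrywise accuracy. They also separate strong from weak signals. We follow this plan. Because we lack restricted isometry, our refitting step is the convex one of multi-stage relaxation \cite{Zh}, and Theorem \ref{thm:dyn} adapts the contraction arguments of \cite{ZLLWY,Zh}.

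We also use the Gaussian decomposition of an Ising model into product measures \cite{BB}, the small-ball method \cite{Men}, and the bound on local fields from \cite{CK}. Cancelling a logistic factor by an exponential weight is familiar from interaction screening \cite{VMLC} and local case-control sampling \cite{FH}. To our knowledge, the symmetric regression model that we extract from this cancellation is new.

\subsection{Main contributions}
\begin{itemize}
\item We construct a convex loss whose minimizer on the true support is, on an event of high probability, an odd Lipschitz function of independent symmetric variables. This removes the $d/n$ remainder and gives entrywise error of order $n^{-1/2}$, up to logarithms, when $n$ is nearly linear in $d$.
\item We prove that a thresholding iteration finds this minimizer. The guarantee depends on the smallest eigenvalue of $J$ and on the local fields that actually occur, rather than on the width. Together with our lower bounds, it determines the sample complexity of \eqref{eq:sg} up to a factor $p^{o(1)}$.
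\end{itemize}

\subsection{Organization}
Section \ref{sec:alg} gives the algorithm and a curvature bound. Section \ref{sec:oracle} studies the oracle estimator and the iteration under a beta-min condition, and Section \ref{sec:general} allows weak couplings. Section \ref{sec:sg} specializes to spin glasses and states the lower bounds. Section \ref{sec:conc} concludes. The appendix contains a road map and the remaining proofs.

\subsection{Notations}
The local field at vertex $i$ is $m_i(x)=h_i+\sum_jJ_{ij}x_j$. When $i$ is fixed and $X\sim\mu$, we write
\[
V=[p]\setminus\{i\},\quad y=X_i,\quad z=(1,X_V),\quad \theta^*=(h_i,(J_{ij})_{j\in V}),\quad m=z^\top\theta^*.
\]
Vectors are indexed by $\{0\}\cup V$, with $0$ for the intercept. The set $S^*\subseteq V$ consists of the neighbors of $i$. Samples are indexed by $k\in[n]$ and iterations by $t$. We write $\I(\cdot)$ for an indicator, $\triangle$ for symmetric difference, and $C$ for absolute constants. For a failure probability $\eta\in(0,1/2]$, let $\ell=\log(np/\eta)$.

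\section{Thresholding pursuit with random margins}\label{sec:alg}
In Sections \ref{sec:alg}--\ref{sec:general}, $J$ and $h$ are deterministic, and all degrees are at most $d$, where $d\ge1$.

\subsection{The algorithm}
Let $\Phi$ be the convex function with $\Phi(0)=0$ and $\Phi'(r)=\min\{(r-1)_+,5\}$. It vanishes on $(-\infty,1]$, is quadratic on $[1,6]$, and is linear afterwards. Draw standard exponential variables $U_1,\dots,U_n$, independent of each other and of the data. For a parameter $\Lambda\ge0$, define
\begin{equation}\label{eq:loss}
\Ln(\theta)=\frac1n\sum_{k=1}^n\Phi\big(U_k-\Lambda-y_kz_k^\top\theta\big).
\end{equation}

\begin{algorithm}[h]
\caption{Random-margin thresholding pursuit, run at each vertex $i$.}\label{alg}
\begin{algorithmic}[1]
\REQUIRE The sample, $\Lambda$, $\lambda$ and $\tau$.
\STATE Draw the margins once. Set $S^0=\emptyset$ and $T=\lceil\log_4p\rceil+1$.
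\FOR{$t=0,\dots,T-1$}
\STATE Choose $\theta^{t+1}\in\arg\min_\theta\{\Ln(\theta)+\lambda\|\theta_{V\setminus S^t}\|_1\}$.
\STATE $S^{t+1}=\{j\in V:|\theta^{t+1}_j|>\tau\}$.
\ENDFOR
\ENSURE The neighborhood $S^T$ and the estimates $\hat J_{ij}=\theta^T_j$, $j\in V$.
\end{algorithmic}
\end{algorithm}

We have $\Phi(r)=\min\{b^2/2+5c:\ b,c\ge0,\ b+c\ge r-1\}$. Hence line 3 is a convex quadratic program with $O(n+p)$ variables, and its minimum is attained. As usual, we count such a program as a polynomial-time operation.

The purpose of the margins is the following identity. Put
\[
R_k=U_k-\Lambda-y_kz_k^\top\theta^*,\qquad I=\{k:R_k\ge0\},\qquad \xi_k=y_kR_k .
\]

\begin{lemma}[Symmetric representation]\label{lem:sym}
(a) If $|m|\le\Lambda$, then for $b=\pm1$ and $r\ge0$,
\begin{equation}\label{eq:dens}
\pr(y=b,\ R\in dr\mid z)=\tfrac12e^{-\Lambda}\sech(m)\,e^{-r}\,dr .
\end{equation}
Consequently, given $I$ and covariates with $\max_k|z_k^\top\theta^*|\le\Lambda$, the variables $(\xi_k)_{k\in I}$ are independent with density $e^{-|\xi|}/2$.

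(b) If $\max_k|z_k^\top\Delta|\le1$, then
\begin{equation}\label{eq:lin}
\Ln(\theta^*+\Delta)=\frac1n\sum_{k\in I}\Phi\big(|\xi_k-z_k^\top\Delta|\big).
\end{equation}
\end{lemma}
\begin{proof}
We have $\pr(y=b\mid z)=e^{bm}/(2\cosh m)$. Since $r+\Lambda+bm\ge0$, the conditional density of $R$ at $r$ is $e^{-r-\Lambda-bm}$. Multiplying the two gives (a).

For (b), the $k$th argument of $\Phi$ is $R_k-y_kz_k^\top\Delta=y_k(\xi_k-z_k^\top\Delta)$. If $k\notin I$, it is less than 1, and the term vanishes. If $k\in I$, it is at least $-1$, and $\Phi(r)=\Phi(|r|)$ for all $r\ge-1$.
\end{proof}

The right side of \eqref{eq:lin} is a robust loss for linear regression with Laplace noise independent of the design. The algorithm does not need to know $I$ or $\xi$.

\subsection{Restricted curvature}
\begin{assumption}\label{a1}
For every vertex $i$, $\mu(|m_i|>\Lambda)\le\eta/(3np)$.
\end{assumption}
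\begin{assumption}\label{a2}
The smallest eigenvalue of $J$ is at least $-L$, where $L\ge1$.
\end{assumption}
Neither assumption involves mixing or decay of correlations. For a sufficiently large absolute constant $C_0$, set
\begin{equation}\label{eq:tuning}
\kappa=\frac{e^{-4\Lambda-6L}}{25000},\qquad K=\frac{C_0}{\kappa},\qquad
\lambda=26\Big(\frac{\ell}{n}\Big)^{1/2},\qquad \tau=K\Big(\frac{\ell}{n}\Big)^{1/2}.
\end{equation}
We take $C_0\ge104$, so that $\tau\ge4\lambda/\kappa$. The tuning does not depend on $d$.
\begin{assumption}\label{a3}
The sample size satisfies $n\ge K^2d\ell$.
\end{assumption}

The curvature of $\Ln$ comes from observations whose residuals lie well inside the quadratic range. Define
\[
A=\{k:3\le R_k\le4\},\qquad Q(v)=\frac1n\sum_{k\in A}\min(|z_k^\top v|,1)^2 .
\]

\begin{theorem}[Restricted curvature]\label{thm:curv}
Under Assumptions \ref{a1}--\ref{a3}, with probability at least $1-\eta/3$, every vertex satisfies
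\begin{equation}\label{eq:curv}
Q(v)\ge\kappa\|v_V\|_2^2\quad\text{whenever}\quad \|v_V\|_2\le1,\quad \|v_V\|_1\le6d^{1/2}\|v_V\|_2 .
\end{equation}
The intercept $v_0$ is unrestricted.
\end{theorem}

\section{Oracle rate under the beta-min condition}\label{sec:oracle}
\subsection{Entrywise accuracy of the oracle estimator}
At each vertex, fix a deterministic set $S$ with $S^*\subseteq S\subseteq V$ and $|S|\le d$. The oracle estimator is
\[
\tilde\theta=\arg\min\{\Ln(\theta):\theta_{V\setminus S}=0\}.
\]

\begin{theorem}[Oracle estimator]\label{thm:oracle}
Under Assumptions \ref{a1}--\ref{a3}, the following holds at all vertices with probability at least $1-\eta$. Inequality \eqref{eq:curv} is satisfied, $\tilde\theta$ exists and is unique, and
\begin{equation}\label{eq:oracle}
\|\tilde\theta_V-\theta^*_V\|_\infty\le\tau,\qquad
\|\nabla\Ln(\tilde\theta)\|_\infty\le\frac\lambda2,\qquad
\max_k|z_k^\top(\tilde\theta-\theta^*)|\le\frac12 .
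\end{equation}
\end{theorem}

The bounds in \eqref{eq:oracle} contain no term of order $d/n$. If $d=p$, we can take $S=V$. The oracle is then the unpenalized minimizer of \eqref{eq:loss}, which we can compute.

\subsection{Exact recovery of the graph}
From now on take $S=S^*$. Let $S_2^*=\{j\in S^*:|\theta_j^*|\le3\tau\}$ be the set of weak couplings, and let $e_t=|S^t\triangle S^*|$.

\begin{theorem}[Thresholding dynamics]\label{thm:dyn}
On the event of Theorem \ref{thm:oracle}, every iteration of Algorithm \ref{alg} satisfies
\[
\|\theta^{t+1}_V-\tilde\theta_V\|_2\le\frac\tau2\,e_t^{1/2},\qquad e_{t+1}\le\frac{e_t}{4}+|S_2^*| .
\]
If $e_t=0$, then $\theta^{t+1}=\tilde\theta$.
\end{theorem}

The distance to the oracle depends only on the number of selection errors, and it has no statistical floor. Since $e_0<p$, the recursion gives
\begin{equation}\label{eq:eT}
e_{T-1}<\tfrac43|S_2^*|+1 .
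\end{equation}

\begin{corollary}[Exact recovery]\label{cor:exact}
Suppose that Assumptions \ref{a1}--\ref{a3} hold and $\min_{ij\in G}|J_{ij}|>3\tau$. With probability at least $1-\eta$, we have $S^T=S^*$ and $\theta^T=\tilde\theta$ at every vertex. In particular, $G$ is recovered and $\max_{i\ne j}|\hat J_{ij}-J_{ij}|\le\tau$.
\end{corollary}
\begin{proof}
Here $S_2^*$ is empty, so \eqref{eq:eT} gives $e_{T-1}=0$. Apply Theorem \ref{thm:dyn} once more.
\end{proof}

\section{Analysis of general couplings}\label{sec:general}
Without a beta-min condition, only the weak couplings separate the output from the oracle.

\begin{corollary}\label{cor:general}
Under Assumptions \ref{a1}--\ref{a3}, with probability at least $1-\eta$, every vertex satisfies
\[
\|\theta^T_V-\theta^*_V\|_\infty\le\tau\big(1+|S_2^*|^{1/2}\big),\qquad
\|\theta^T_V-\theta^*_V\|_2\le2\tau|S^*|^{1/2}.
\]
\end{corollary}
\begin{proof}
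Since $e_{T-1}$ is an integer, \eqref{eq:eT} implies $e_{T-1}\le2|S_2^*|$. Thus $\|\theta^T_V-\tilde\theta_V\|_2\le\tau|S_2^*|^{1/2}$. Now use \eqref{eq:oracle} and the fact that $\tilde\theta_V-\theta_V^*$ is supported on $S^*$.
\end{proof}

\section{Spin glasses and optimality}\label{sec:sg}
\begin{theorem}\label{thm:sg}
Let $(J,h)$ follow \eqref{eq:sg}, and let $n\ge12$. With probability at least $1-\eta$, Assumptions \ref{a1} and \ref{a2} hold with
\[
\Lambda=4\beta^2+3\beta\ell^{1/2},\qquad L=1+2\beta\ell^{1/2}.
\]
For these values, $K=C\exp(16\beta^2+24\beta\ell^{1/2})$.
\end{theorem}

\begin{theorem}[Lower bounds]\label{thm:lower}
Fix $\beta>0$. Let $G_0$ be any graph with degrees at most $d$ that contains a matching of at least $p/4$ edges. Let the $g_{ij}$ be random signs. In each of the following two cases, every estimator fails to recover some subgraph $G$ of $G_0$ with probability at least $1/2-o(1)$:
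\begin{enumerate}
\item[(a)] $h=0$ and $n\le d\log p/(2\beta^2)$;
\item[(b)] the $g_i$ are standard Gaussian and $n\le d\exp\{\beta(\log p)^{1/2}\}$.
\end{enumerate}
In the SK model with standard Gaussian $g_{ij}$, every estimator satisfies
\begin{enumerate}
\item[(c)] $\pr(|\hat J_{12}-J_{12}|\le\epsilon)\le\epsilon(n+p/\beta^2)^{1/2}$ for all $\epsilon>0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Propositions \ref{pro1} and \ref{pro2}]
The lower bounds follow from Theorem \ref{thm:lower}. For the upper bounds, take $\eta=1/p$ and the values in Theorem \ref{thm:sg}.

We first check that $K^2d\ell=o(n)$. If $n\le p^2$, then $\ell\le4\log p$, so
\[
K^2\ell\le C\log p\cdot\exp\{32\beta^2+96\beta(\log p)^{1/2}\}=o(n/d).
\]
If $n>p^2$, then $d\le n^{1/2}$ and $K^2\ell=n^{o(1)}$.

Hence Assumption \ref{a3} holds for large $p$, and $\tau=o(d^{-1/2})$. In particular $3\tau<a\beta d^{-1/2}$, and Corollary \ref{cor:exact} proves Proposition \ref{pro1}.

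For Proposition \ref{pro2}, use Theorem \ref{thm:oracle} with $S=V$. Here $\ell\le3\log n$ and $24\sqrt3<50$, so $\tau\le n^{-1/2}\exp\{50\beta(\log n)^{1/2}\}$ for large $p$.
\end{proof}

\section{Conclusion and Discussion}\label{sec:conc}
A spin glass on any graph can be learned, at any fixed temperature, from a number of samples that is linear in the degree up to a factor $p^{o(1)}$. The thresholding iteration reduces the problem to the accuracy of an oracle, and the random margins remove the bias of that oracle.

Some finer questions remain. In zero field, we leave a gap between $d\log p$ and $d\exp\{O(\sqrt{\log p})\}$. Under Gaussian fields, we have not determined the constant in the exponent. On sparse graphs with many weak couplings, we do not claim that the entrywise bound in Corollary \ref{cor:general} is optimal. Finally, our analysis treats one row at a time, whereas an optimal bound in total variation would require joint control of the rows.

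\appendix
\section{Road map and tools}
Appendix \ref{app:curv} obtains curvature from a decomposition into product measures. Appendix \ref{app:oracle} combines it with Lemma \ref{lem:sym} to show that the oracle is odd and Lipschitz in the noise. Appendix \ref{app:dyn} compares the iterates with the oracle. Appendices \ref{app:sg} and \ref{app:lower} treat random couplings.

Besides symmetrization, the contraction principle, the bounded differences inequality and the inequalities of Fano and Pinsker (see \cite{BLM}), we use two published results.
\begin{itemize}
\item[(F1)] If $f$ is $M$-Lipschitz and $\Gamma$ is a standard Gaussian vector, then $\pr(|f(\Gamma)-\E f(\Gamma)|>s)\le2e^{-s^2/(2M^2)}$ \cite[Theorem 5.6]{BLM}.
\item[(F2)] Let $Y_e$ be independent symmetric $p\times p$ matrices, and let $D_e$ be fixed symmetric matrices with $\E e^{sY_e}\preceq e^{s^2D_e^2/2}$ for all $s>0$. Then $\pr\{\lambda_{\max}(\sum_eY_e)\ge r\}\le p\exp\{-r^2/(2\|\sum_eD_e^2\|)\}$ \cite[Corollary 3.7]{Tro}.
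\end{itemize}

Fix a vertex $i$. Let $\rho$ be the Ising model on $V$ with parameters $J_{VV}$ and $h_V$. Summing over $X_i$ shows that
\begin{equation}\label{eq:cavity}
\mu(X_V=x)=\frac{\rho(x)\cosh m(x)}{N},\qquad N=\E_\rho\cosh m\ge1 .
\end{equation}

\section{Proof of Theorem \ref{thm:curv}}\label{app:curv}
Since $Q(sv)\ge s^2Q(v)$ for $0\le s\le1$, it suffices to treat $\|v_V\|_2=1$. Write $q(r)=\min(|r|,1)^2$.

\emph{Step 1: anti-concentration under $\rho$.}
The matrix $B=J_{VV}+L\,\mathrm{Id}$ is positive semidefinite. Draw $x\sim\rho$ and an independent standard Gaussian vector $\Gamma$, and put $Y=B^{1/2}x+\Gamma$. The joint density of $(x,Y)$ is proportional to
\[
\exp\big(h_V^\top x+Y^\top B^{1/2}x-\|Y\|_2^2/2\big).
\]
Given $Y$, the spins are therefore independent, with fields $H=h_V+Bx+B^{1/2}\Gamma$. The conditional variance of $v_V^\top x$ is
\[
\sigma^2=\sum_{j\in V}v_j^2\sech^2H_j\le1 .
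\]
Let $x'$ be a conditionally independent copy of $x$, and let $D=v_V^\top(x-x')$. Its summands are conditionally independent, symmetric and bounded by 2. Hence
\[
\E(D^2\mid Y)=2\sigma^2,\qquad \E(D^4\mid Y)\le12\sigma^4+8\sigma^2\le20\sigma^2 .
\]
The inequality $D^2\le20q(D)+D^4/20$ gives $\E\{q(D)\mid Y\}\ge\sigma^2/20$. Also $q(D)\le2q(v_0+v_V^\top x)+2q(v_0+v_V^\top x')$. It follows that
\[
\E\{q(v_0+v_V^\top x)\mid Y\}\ge\sigma^2/80 .
\]

\emph{Step 2: return to $\mu$.}
Average the last bound and apply \eqref{eq:cavity} to both sides. This gives
\[
\E\{\sech(m)\,q(z^\top v)\}\ge\frac1{80}\min_{j\in V}\E\{\sech(m)\sech^2H_j\},
\]
where now $X\sim\mu$ and
\[
H_j=m_j(X)-J_{ij}X_i+LX_j+L^{1/2}\gamma_j ,
\]
with $\gamma_j$ standard Gaussian and independent of $X$. Assumption \ref{a2}, applied to a $2\times2$ principal submatrix, gives $|J_{ij}|\le L$.

The event $\{|m_i|\le\Lambda,\ |m_j|\le\Lambda,\ |\gamma_j|\le1\}$ has probability at least $1/2$. On it, $|H_j|\le\Lambda+3L$. Using $\sech r\ge e^{-|r|}$, we obtain
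\[
\E\{\sech(m)\,q(z^\top v)\}\ge e^{-3\Lambda-6L}/160 .
\]
By Assumptions \ref{a1} and \ref{a3}, $\mu(|m|>\Lambda)\le1/n\le e^{-3\Lambda-6L}/320$. Therefore \eqref{eq:dens} yields
\[
\E Q(v)\ge(e^{-3}-e^{-4})\,e^{-\Lambda}\cdot\frac{e^{-3\Lambda-6L}}{320}\ge2\kappa .
\]

\emph{Step 3: uniformity.}
Let $\|v_V\|_1\le6d^{1/2}$. If $|v_0|\ge6d^{1/2}+1$, then $Q(v)=|A|/n$, whatever the value of $v_0$. We may thus assume $\|v\|_1\le13d^{1/2}$.

The function $q$ is 2-Lipschitz, vanishes at zero and takes values in $[0,1]$. By symmetrization, contraction and bounded differences, with probability at least $1-\eta/(3p)$,
\[
\sup_{\|v\|_1\le13d^{1/2}}\{\E Q(v)-Q(v)\}
\le52\Big\{\frac{2d\log(2p)}{n}\Big\}^{1/2}+\Big\{\frac{\log(3p/\eta)}{2n}\Big\}^{1/2}.
\]
The right side is at most $\kappa$ by Assumption \ref{a3}. A union bound over the vertices finishes the proof. \qed

\section{Proof of Theorem \ref{thm:oracle}}\label{app:oracle}
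By Assumption \ref{a1}, all $np$ local fields in the sample lie in $[-\Lambda,\Lambda]$ with probability at least $1-\eta/3$. Fix a vertex. Condition on $I$ and on covariates with $\max_k|z_k^\top\theta^*|\le\Lambda$. By Lemma \ref{lem:sym}, $\xi=(\xi_k)_{k\in I}$ has independent Laplace coordinates.

\emph{Step 1: a constrained estimator.}
Consider the symmetric convex set
\[
\mathcal C=\{\Delta:\ \Delta_{V\setminus S}=0,\ \max_{k\le n}|z_k^\top\Delta|\le1\}.
\]
Let $\Delta(\xi)$ minimize the right side of \eqref{eq:lin} over $\mathcal C$. A minimizer exists because the fitted values range over a compact polytope. Let $\psi(r)=\mathrm{sign}(r)\Phi'(|r|)$. This function is odd, nondecreasing and 1-Lipschitz, and it is constant on $[6,\infty)$.

Clipping each $\xi_k$ to $[-7,7]$ changes the objective on $\mathcal C$ only by a constant. It changes neither $A=\{k\in I:3\le|\xi_k|\le4\}$ nor the values $\psi(\xi_k-z_k^\top\Delta)$. In Steps 1--3, let $\xi$ denote the clipped vector.

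Let $\mathcal G\subseteq[-7,7]^I$ be the set of $\xi$ for which \eqref{eq:curv} holds. It depends on $\xi$ only through $A$, so $\mathcal G=-\mathcal G$. For $\xi\in\mathcal G$ we have $|A|\ge\kappa n$, because $Q\le|A|/n$. By rescaling \eqref{eq:curv}, we also have
\begin{equation}\label{eq:re}
\sum_{k\in A}(z_k^\top v)^2\ge\kappa n\|v_V\|_2^2\qquad\text{if }v_{V\setminus S}=0 .
\end{equation}

\emph{Step 2: Lipschitz bounds.}
Take $\xi,\xi'\in\mathcal G$, with minimizers $\Delta,\Delta'$. For $k\in I$, put $w_k=z_k^\top\Delta$ and $r_k=\xi_k-w_k$, and define $w',r'$ in the same way. Adding the two first-order optimality conditions gives $\langle\psi(r)-\psi(r'),w-w'\rangle\ge0$. Since $\psi$ is nondecreasing and 1-Lipschitz,
\[
\|\psi(r)-\psi(r')\|_2^2\le\langle\psi(r)-\psi(r'),r-r'\rangle\le\langle\psi(r)-\psi(r'),\xi-\xi'\rangle .
\]
Therefore
\begin{equation}\label{eq:lip1}
\|\psi(r)-\psi(r')\|_2\le\|\xi-\xi'\|_2 .
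\end{equation}

Let $A$ be the set associated with $\xi$. For $k\in A$ we have $2\le|r_k|\le5$, so $\psi$ has slope one on $[r_k-1,r_k+1]$. Hence $|\psi(r_k)-\psi(r_k')|\ge\min(|r_k-r_k'|,1)$. As $|w_k-w_k'|\le2$, this gives
\[
|w_k-w_k'|\le2\min(|w_k-w_k'|,1)\le2|\xi_k-\xi_k'|+2|\psi(r_k)-\psi(r_k')| .
\]
By \eqref{eq:lip1}, $\|(w-w')_A\|_2\le4\|\xi-\xi'\|_2$. With $v=\Delta-\Delta'$, inequality \eqref{eq:re} now yields
\begin{equation}\label{eq:lip2}
\|v_V\|_2\le4(\kappa n)^{-1/2}\|\xi-\xi'\|_2 .
\end{equation}
Any two covariate vectors have the same intercept. Thus, for every $k\le n$,
\begin{equation}\label{eq:lip3}
|z_k^\top v|\le\min_{k'\in A}|z_{k'}^\top v|+2\|v_V\|_1\le12\Big(\frac{d}{\kappa n}\Big)^{1/2}\|\xi-\xi'\|_2 .
\end{equation}
Taking $\xi'=\xi$ shows that the minimizer is unique on $\mathcal G$. The objective is invariant under $(\xi,\Delta)\mapsto(-\xi,-\Delta)$, so $\Delta(-\xi)=-\Delta(\xi)$.

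By \eqref{eq:lip1}--\eqref{eq:lip3}, the following functions are odd and Lipschitz on $\mathcal G$:
\[
\begin{array}{ll}
\Delta_j(\xi)\quad(j\in V), & \text{with constant }4(\kappa n)^{-1/2};\\[3pt]
z_k^\top\Delta(\xi)\quad(k\le n), & \text{with constant }12\{d/(\kappa n)\}^{1/2};\\[3pt]
n^{-1}\sum_{k\in I}z_{kj}\,\psi\{\xi_k-z_k^\top\Delta(\xi)\}\quad(j\in V), & \text{with constant }n^{-1/2}.
\end{array}
\]

\emph{Step 3: concentration.}
Let $f$ be one of these functions, with Lipschitz constant $M$. Define
\[
F(\xi)=\inf_{\xi'\in\mathcal G}\{f(\xi')+M\|\xi-\xi'\|_2\}.
\]
Then $\{F(\xi)-F(-\xi)\}/2$ is odd and $M$-Lipschitz on $\mathbb R^I$, and it equals $f$ on $\mathcal G$. Its expectation is zero.

A clipped Laplace variable is a 5-Lipschitz function of a standard Gaussian variable. Indeed, let $\varphi$ and $\bar F$ be the Gaussian density and tail. Use the odd map that sends $g\ge0$ to $\min[7,-\log\{2\bar F(g)\}]$. It is constant for $g\ge\sqrt{14}$, because $2\bar F(g)\le e^{-g^2/2}$. Before it becomes constant, its derivative is $\varphi(g)/\bar F(g)\le1+g\le5$.

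By (F1),
\[
\pr\big(\xi\in\mathcal G,\ |f(\xi)|>13M\ell^{1/2}\big)\le2e^{-3\ell}.
\]
Over all vertices there are at most $p(n+2p)$ functions, so these events have total probability at most $\eta/3$. Combine this with Theorem \ref{thm:curv} and the bound on the local fields. With probability at least $1-\eta$, every vertex satisfies \eqref{eq:curv} and
\[
\|\Delta_V\|_\infty\le52\Big(\frac{\ell}{\kappa n}\Big)^{1/2}\le\tau,\qquad
\max_k|z_k^\top\Delta|\le156\Big(\frac{d\ell}{\kappa n}\Big)^{1/2}\le\frac12 ,
\]
and every function in the third family is at most $13(\ell/n)^{1/2}=\lambda/2$ in absolute value.

\emph{Step 4: removing the constraint.}
On this event the inequality constraints in $\mathcal C$ are inactive, and \eqref{eq:lin} holds in a neighborhood of $\Delta$. So $\theta^*+\Delta$ is the unique local minimizer of $\Ln$ in that neighborhood subject to $\theta_{V\setminus S}=0$. By convexity it is the unique global one, namely $\tilde\theta$.

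The gradient of $\Ln$ at $\tilde\theta$ vanishes on $\{0\}\cup S$. Its other coordinates are, up to sign, functions in the third family. This proves \eqref{eq:oracle}. \qed

\section{Proof of Theorem \ref{thm:dyn}}\label{app:dyn}
We prove by induction that $e_t\le3d$, together with the stated bounds. Initially $e_0\le d$.

Let $v=\theta^{t+1}-\tilde\theta$ and $s\in(0,1]$. For $k\in A$, \eqref{eq:oracle} shows that the $k$th argument of $\Phi$ in $\Ln(\tilde\theta)$ lies in $[2,5]$. Since $\Phi$ is convex and $\Phi''=1$ on $(1,6)$,
\[
\Ln(\tilde\theta+sv)-\Ln(\tilde\theta)-s\nabla\Ln(\tilde\theta)^\top v\ge Q(sv)/2 .
\]
By convexity, the penalized objective is no larger at $\tilde\theta+sv$ than at $\tilde\theta$. The gradient $\nabla\Ln(\tilde\theta)$ vanishes on $\{0\}\cup S^*$ and is at most $\lambda/2$ in absolute value elsewhere. Writing $O=V\setminus(S^*\cup S^t)$, we obtain
\begin{equation}\label{eq:basic}
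\frac{Q(sv)}2\le s\lambda\Big(\|v_{S^*\setminus S^t}\|_1+\frac12\|v_{S^t\setminus S^*}\|_1-\frac12\|v_O\|_1\Big)
\le s\lambda e_t^{1/2}\|v_V\|_2 .
\end{equation}
As $Q\ge0$, it follows that $\|v_O\|_1\le2\|v_{S^*\cup S^t}\|_1$. Hence
\[
\|v_V\|_1\le3(d+e_t)^{1/2}\|v_V\|_2\le6d^{1/2}\|v_V\|_2 .
\]
If $v_V\ne0$, take $s=\min(1,1/\|v_V\|_2)$. Then \eqref{eq:curv} and \eqref{eq:basic} give
\[
s\|v_V\|_2\le2\lambda e_t^{1/2}/\kappa\le\tau e_t^{1/2}/2 .
\]
The right side is less than 1, since $\tau d^{1/2}\le1$ by Assumption \ref{a3} and $e_t\le3d$. So $s=1$, and the first bound follows.

If $e_t=0$, then $v_V=0$, and \eqref{eq:basic} gives $Q(v)=0$. Since $A$ is nonempty, $v_0=0$ as well.

Finally, take $j\in S^{t+1}\triangle S^*$ with $j\notin S_2^*$. If $j\notin S^*$, then $\tilde\theta_j=0$ and $|\theta_j^{t+1}|>\tau$. If $j\in S^*$, then $|\tilde\theta_j|>2\tau$ and $|\theta_j^{t+1}|\le\tau$. In both cases $|v_j|>\tau$. Therefore
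\[
e_{t+1}\le|S_2^*|+\|v_V\|_2^2/\tau^2\le|S_2^*|+e_t/4\le3d ,
\]
which completes the induction. \qed

\section{Proof of Theorem \ref{thm:sg}}\label{app:sg}
For the local fields we follow \cite{CK}. The measure $\rho$ in \eqref{eq:cavity} is independent of $h_i$ and of row $i$ of $J$. For fixed $x$, we have $\E e^{b\,m(x)}\le e^{b^2\beta^2}$ for every real $b$.

Take $b=\Lambda/(2\beta^2)\ge1$, and use $\cosh(m)\I(|m|>\Lambda)\le e^{b|m|-(b-1)\Lambda}$. Then \eqref{eq:cavity} gives
\[
\E\,\mu(|m_i|>\Lambda)\le2\exp\Big(\Lambda-\frac{\Lambda^2}{4\beta^2}\Big)\le2e^{-2\ell}.
\]
By Markov's inequality and a union bound, Assumption \ref{a1} fails with probability at most $6np^2e^{-2\ell}/\eta=6\eta/n\le\eta/2$.

For an edge $e=ij$, let $D_e$ be the symmetric matrix with entries $\beta d^{-1/2}$ in positions $(i,j)$ and $(j,i)$, and zeros elsewhere. Diagonalizing $D_e$ shows that $Y_e=-g_{ij}D_e$ satisfies the hypothesis of (F2). Moreover, $\|\sum_eD_e^2\|\le\beta^2$. Thus Assumption \ref{a2} fails with probability at most $pe^{-2\ell}\le\eta/2$. The formula for $K$ follows from \eqref{eq:tuning}. \qed

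\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}
Let $\alpha=\beta d^{-1/2}$, and let $\mathcal M$ be the matching. The second derivative of the log partition function in one coupling is a variance, and is at most 1.

\emph{(a)} Delete a uniformly random edge of $\mathcal M$ from $G_0$, and reveal all the signs on $G_0$ to the estimator. Each resulting model has Kullback--Leibler divergence at most $\alpha^2/2$ from the model on $G_0$. By Fano's inequality, the error probability is at least
\[
1-\frac{n\alpha^2/2+\log2}{\log(p/4)}\ge\frac34-o(1).
\]

\emph{(b)} Delete each edge of $\mathcal M$ independently with probability $1/2$. For a given edge of $\mathcal M$, both endpoints have fields above $\beta(\tfrac12\log p)^{1/2}$ with probability at least $p^{-1/2}/(C\log p)$. These events are independent, so such an edge exists with probability tending to 1. Condition on the fields, and let $ij$ be the first such edge.

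Reveal the fields, all the signs and the status of every other edge. What remains is a test, with equal prior weights, between the model $\mu_0$ without $ij$ and the model $\mu_1$ with it.

Put $\omega=\alpha g_{ij}(X_iX_j-1)$, so that $\mu_1\propto\mu_0e^{\omega}$. Then
\[
\mathrm{KL}(\mu_0\|\mu_1)=\log\E_{\mu_0}e^\omega-\E_{\mu_0}\omega
\le\E_{\mu_0}(e^\omega-1-\omega)\le2\alpha^2e^{2\alpha}\mu_0(X_i\ne X_j).
\]
Let $\rho$ and $m$ be as in \eqref{eq:cavity} for $\mu_0$ at vertex $i$. Two applications of the Cauchy--Schwarz inequality give
\[
\mu_0(X_i=-1)\le\frac{\E_\rho e^{-m}}{\E_\rho e^{m}}\le(\E_\rho e^{-m})^2\le\E_\rho e^{-2m}.
\]
Averaged over the signs at $i$, the right side is at most $e^{-2h_i+2\beta^2}$. The same bound holds at $j$. Hence
\[
n\,\E\,\mathrm{KL}(\mu_0\|\mu_1)\le4\beta^2e^{2\beta+2\beta^2}\,\frac nd\,\exp\{-\beta(2\log p)^{1/2}\}\to0 .
\]
By Pinsker's and Jensen's inequalities, the error probability is at least $1/2-o(1)$.

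In both (a) and (b), the error was averaged over random subgraphs. Some fixed subgraph has at least this error.

\emph{(c)} Condition on the sample and on all other parameters. The posterior density $f$ of $J_{12}$ satisfies $0<-(\log f)''\le M$, where $M=n+p/\beta^2$. If $s_0$ is its mode, then $f(s)\ge f(s_0)e^{-M(s-s_0)^2/2}$. Integrating gives $f(s_0)\le\{M/(2\pi)\}^{1/2}$. So every interval of length $2\epsilon$ has posterior probability at most $\epsilon M^{1/2}$. \qed

\end{document}
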